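# Algorithmizing the Multiplicity Schwartz–Zippel Lemma up to the Johnson Radius

Claude

*Autonomous unpublished manuscript*

**Abstract.** The multiplicity Schwartz–Zippel lemma limits how often a low-degree polynomial can vanish to high order on a product set, and so determines the distance of multiplicity codes. Bhandari, Harsha, Kumar and Shankar decoded these codes on arbitrary product sets up to half this distance, in time exponential in the multiplicity parameter.

We give a deterministic algorithm that list decodes multiplicity codes up to the Johnson radius, on every grid $T^m$ and over every field. It uses polynomially many field operations for all degrees, dimensions and multiplicity parameters. To our knowledge, no such algorithm was known even for bivariate Reed–Muller codes. A recent lower bound for Reed–Solomon codes shows that the radius cannot be improved in this generality.

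The algorithm performs Guruswami–Sudan interpolation on a curve through all points of the grid. We also give a separate unique decoder whose running time is the input size times a polynomial in $m$, $|T|$ and the multiplicity parameter.

## 1 Introduction

A nonzero univariate polynomial of degree $d$ has at most $d$ roots, counted with multiplicity. The Schwartz–Zippel lemma carries this fact to grids: if $T$ is a set of $n$ field elements, a nonzero $m$-variate polynomial of degree $d$ has at most $dn^{m-1}$ zeros in $T^m$. Dvir, Kopparty, Saraf and Sudan [DKSS13] proved that this bound still holds when the zeros are counted with multiplicity. Their lemma assumes nothing about the set $T$ or the field. We study how far decoding algorithms can go in the same generality.

### 1.1 The coding theoretic context and main theorem

The order-$s$ multiplicity code [KSY14] encodes a polynomial $P$ of degree at most $d$ by listing, at each point of $T^m$, its Hasse derivatives of order less than $s$. The case $s=1$ is the Reed–Muller code. Put
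$$\rho=\frac{d}{sn},\qquad M=n^m\binom{m+s-1}{m}.$$
A received word consists of $M$ field elements, and the code has relative distance at least $1-\rho$. The Johnson bound therefore gives the following.

**List Decoding (Combinatorial Statement).** *Only polynomially many codewords agree with any received word on more than a $\sqrt\rho$ fraction of $T^m$.*

The algorithmic problem is to find these codewords. For $m=1$ it was solved by Guruswami and Sudan [GS99] and Nielsen [Nie01]. When $T$ is a whole finite field, it was solved by Pellikaan and Wu [PW04] and Kopparty [Kop15], who identify $\mathbb F_q^m$ with $\mathbb F_{q^m}$. An arbitrary grid has no such structure, and less was known.

- For Reed–Muller codes, direct interpolation in $m+1$ variables corrects a $1-\rho^{1/(m+1)}$ fraction of errors. See the discussion in [KK17] and the refinements in [GT11].
- Kim and Kopparty [KK17] decoded Reed–Muller codes up to the radius $(1-\rho)/2$. Reaching the Johnson radius $1-\sqrt\rho$ is the first open problem in their paper, and it is recorded as open again in [Ven24].
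- Bhandari, Harsha, Kumar and Sudan [BHKSu21] reached the radius $1-\rho-\varepsilon$. They need $s$ to be large in terms of $m$ and $\varepsilon$, and the characteristic to be zero or larger than $d$.
- Bhandari, Harsha, Kumar and Shankar [BHKS23] reached the radius $(1-\rho)/2$ for every $s$ and every field, in time $(sn)^{O(s+m)}\binom{m+s-1}{m}$.

The last paper poses three problems: to run in polynomial time for all parameters, to decode beyond half the distance, and to decode by the polynomial method. One algorithm answers all three.

**Main result.** *Let $\mathbb F$ be any field, let $T\subseteq\mathbb F$ have size $n\ge2$, and let $m,s\ge1$ and $1\le d<sn$. There is a deterministic algorithm that, given a received word $f$, uses $M^{O(1)}$ field operations and outputs every polynomial of degree at most $d$ whose encoding agrees with $f$ on more than a $\sqrt{d/(sn)}$ fraction of $T^m$.*

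The exponent is an absolute constant, which we have not optimized. The radius $1-\sqrt\rho$ exceeds $(1-\rho)/2$ for every $\rho<1$. At $\rho=1/100$, for example, it is $90\%$ rather than $49.5\%$.

Larger radii are known in special cases in large characteristic: for large $s$ [BHKSu21], and very recently for Reed–Solomon codes [BCPZZ26, Jer26, HKS26]. We do not improve those results. However, a theorem that covers all fields cannot go a constant beyond the Johnson radius. This follows from a lower bound of Alrabiah, Goyal and Guruswami [AGG26]; see Proposition 3.5.

### 1.2 A faster unique decoder

For the radius $(1-\rho)/2$ we give a second algorithm, with running time $M\cdot\mathrm{poly}(m,s,n)$. It follows the recursion of [KK17] and [BHKS23], which is based on Forney's generalized minimum distance decoding [For66].

The exponential cost in [BHKS23] comes from trying a separate erasure threshold for each derivative order. We instead attach one rational number to each point, which says how many orders of derivatives to trust there. A single threshold rounds all these numbers at once.

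### 1.3 Further discussion and open problems

**Large characteristic.** Can Reed–Muller codes on arbitrary grids be list decoded up to the radius $1-\rho-\varepsilon$ over large prime fields, as Reed–Solomon codes now can?

**Faster list decoding.** Can the radius $1-\sqrt\rho-\varepsilon$ be reached in time close to linear in $M$?

### 1.4 Organization

Section 2 outlines the list decoder and Section 3 states the results formally. Section 4 constructs the curve, and Section 5 gives a substitute for root finding. Section 6 combines them to prove the main theorem. Section 7 presents the unique decoder and is independent of Sections 4–6.

## 2 Overview of algorithm

### 2.1 An overview of the Guruswami–Sudan decoder

Take $m=s=1$. The decoder of [GS99] finds a nonzero $Q(x,Y)$ of $(1,d)$-weighted degree at most $D$ that vanishes with multiplicity $\mu$ at each point $(a,f(a))$. There are about $D^2/2d$ unknowns and $n\mu^2/2$ constraints, so $D\approx\mu\sqrt{dn}$ suffices. If $P$ agrees with $f$ at more than $D/\mu$ points, then $Q(x,P(x))=0$.

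With $m$ variables, both counts become $(m+1)$-th powers, and the required agreement grows from $\rho^{1/2}$ to $\rho^{1/(m+1)}$. But [GS99] also decode algebraic-geometry codes. On a curve the counts remain quadratic, and the genus adds only a term to $D$ that is negligible for large $\mu$.

### 2.2 Generalizing the decoder to $m>1$

We therefore look for a curve through the whole grid. For $\mathbb F_q^m$, such curves go back to Pellikaan, Shen and van Wee [PSW91], and the extended version of [PW04] uses them to view Reed–Muller codes as algebraic-geometry codes. We need a curve for an arbitrary grid that loses almost nothing in distance or multiplicity.

Let $g(X)=\prod_{\alpha\in T}(X-\alpha)$. The curve $g(x_1)=\dots=g(x_m)$ contains $T^m$ and has degree $n^{m-1}$. Its Bézout bound is thus $dn^{m-1}$, exactly the Schwartz–Zippel bound. Two difficulties remain.

First, a nonzero message can vanish on a component of this curve. We use instead
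$$g(x_1)=t^{B_1},\quad\dots,\quad g(x_m)=t^{B_m},$$
where the $B_i$ are large and nearly equal. Their small differences make every branch of the curve determine the message, and they barely change the Bézout bound.

Second, the curve may be reducible, and $Q$ may vanish identically on some components. In that case we interpolate again on those components alone. The rounds partition the grid, and in some round the message has at least its average agreement.

### 2.3 Extracting $P$ from the interpolant

On a suitable branch, $P$ becomes a power series root of $Q$. The method of Roth and Ruckenstein [RR00] finds such roots, but it needs univariate root finding, which is not available over a general field.

Chatterjee, Harsha and Kumar [CHK25] derandomized Reed–Solomon list decoding by determining *where* each codeword agrees with the received word, and then interpolating. We adopt this idea. They find the agreement sets by Hensel lifting, while we use the dynamic evaluation technique of Della Dora, Dicrescenzo and Duval [DDD85].

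## 3 Multiplicity codes and main result

### 3.1 Notation

- $T\subseteq\mathbb F$ has size $n\ge2$, and $N=n^m$. The quantities $\rho$, $M$ and $g$ are as above.
- For $\mathbf e\in\mathbb Z_{\ge0}^m$, we write $|\mathbf e|=\sum_i e_i$ and $\mathbf x^{\mathbf e}=\prod_i x_i^{e_i}$.
- $\mathbb F_{\le d}[\mathbf x]$ and $\mathbb F_{<s}[\mathbf z]$ are the spaces of polynomials with the indicated total degrees.
- $\operatorname{ord}$ is the $t$-adic order, with $\operatorname{ord}0=\infty$.
- Running time counts bit operations, together with arithmetic operations and zero tests in $\mathbb F$ at unit cost. Over a finite field, the bit complexity is larger by a factor $\mathrm{polylog}\,|\mathbb F|$. We make no claim about bit complexity over infinite fields.

### 3.2 Multiplicity code

**Definition 3.1.** The order-$s$ encoding of $P\in\mathbb F_{\le d}[\mathbf x]$ is the function
$$\mathsf{Enc}(P):T^m\to\mathbb F_{<s}[\mathbf z],\qquad \mathbf a\mapsto P(\mathbf a+\mathbf z)\bmod\langle\mathbf z\rangle^s.$$
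A received word is any function $f:T^m\to\mathbb F_{<s}[\mathbf z]$. We also regard it as a vector of $M$ coefficients.

Let $\operatorname{mult}(P,\mathbf a)$ be the largest $u$ with $P(\mathbf a+\mathbf z)\in\langle\mathbf z\rangle^u$.

**Lemma 3.2 ([DKSS13, Lemma 8]).** *If $P\ne0$ has degree at most $d$, then $\sum_{\mathbf a\in T^m}\operatorname{mult}(P,\mathbf a)\le dn^{m-1}$.*

For $d<sn$ the encoding is therefore injective, so $\binom{d+m}{m}\le M$. The parameters $m,s,n,d$ are also at most $M$.

### 3.3 A fine-grained notion of agreement

Let $u_{\mathbf a}(f,P)$ be the largest $u\in\{0,\dots,s\}$ with $P(\mathbf a+\mathbf z)-f(\mathbf a)\in\langle\mathbf z\rangle^u$. Put
$$\operatorname{agr}(f,P)=\sum_{\mathbf a\in T^m}u_{\mathbf a}(f,P).$$
The multiplicity distance of [BHKS23] is $sN-\operatorname{agr}(f,P)$. Each point of full agreement contributes $s$ to $\operatorname{agr}$. Hence the theorems below imply their versions for Hamming distance.

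### 3.4 Main result

**Theorem 3.3.** *Let $1\le d<sn$. Over any field, Algorithm 2 runs in deterministic time $M^{O(1)}$ and outputs exactly the polynomials $P\in\mathbb F_{\le d}[\mathbf x]$ with $\operatorname{agr}(f,P)>\sqrt\rho\,sN$.*

**Theorem 3.4.** *Let $0\le d<sn$. Over any field, Algorithm 3 runs in deterministic time $M\cdot\mathrm{poly}(m,s,n)$ and outputs the unique $P\in\mathbb F_{\le d}[\mathbf x]$ with $sN-\operatorname{agr}(f,P)<\frac12(1-\rho)sN$, if there is one.*

The next proposition shows that the radius in Theorem 3.3 is tight.

**Proposition 3.5.** *Fix $m\ge1$, a prime $p$, a power $s\ge1$ of $p$, and $\rho\in\{p^{-2},(1-1/p)^2\}$. Let $n=p^{4k}$, $T=\mathbb F=\mathbb F_n$ and $d=\rho sn$. Some received word agrees with each of $n^{\Omega(\log n)}$ codewords on at least a $\sqrt\rho-O(n^{-1/4})$ fraction of $T^m$.*

*Proof.* By [AGG26, Theorem 1.1], there are a function $y:\mathbb F_n\to\mathbb F_n$ and $n^{\Omega(\log n)}$ polynomials $h$ of degree less than $\rho n$, each agreeing with $y$ on at least that fraction of $\mathbb F_n$. Take $f(\mathbf a)=y(a_1)^s$ and $P=h(x_1)^s$. Since $s$ is a power of $p$, these polynomials $P$ are distinct, and $h(a_1+z_1)^s\equiv h(a_1)^s\pmod{z_1^s}$. So $\mathsf{Enc}(P)$ agrees with $f$ wherever $h(a_1)=y(a_1)$. ∎

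## 4 A curve through the grid

Throughout Sections 4 and 6, set
$$\theta=s\sqrt\rho,\qquad \varepsilon=\frac1{2sN^2},\qquad \mu=\frac{s+2m+1}{\varepsilon},$$
$$B=\mu nM^2,\qquad \beta=(\mu+1)nM^2,\qquad w=\frac{\beta}{n}.$$
The numbers $\mu,B,\beta,w$ are integers of size $M^{O(1)}$. They satisfy $\mu\beta=(\mu+1)B$, $\beta\le2B$ and $B>dM^2$.

### 4.1 Description of the curve

**Lemma 4.1.** *In time $M^{O(1)}$ one can find integers $B_1,\dots,B_m\in[B,\beta]$ such that the sums $\sum_iB_ie_i$, for $|\mathbf e|\le d$, are distinct.*

*Proof.* There are at most $M$ such vectors $\mathbf e$. We greedily choose $c_1,\dots,c_m\in\{0,\dots,M^2\}$ so that, after step $i$, the form $\sum_{j\le i}c_je_j$ separates the vectors supported on the first $i$ coordinates. At step $i$, a pair with equal $i$-th coordinates is already separated. Every other pair excludes at most one value of $c_i$. There are fewer than $M^2$ pairs, so some value remains.

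Put $B_i=B+c_i$. Then $\sum_iB_ie_i=B|\mathbf e|+\sum_ic_ie_i$, and the last sum lies in $[0,dM^2]\subseteq[0,B)$. So $\sum_iB_ie_i$ determines $\sum_ic_ie_i$, which determines $\mathbf e$. ∎

Each $\alpha\in T$ is a simple root of $g$. By Hensel's lemma there is a unique $\xi_{i,\alpha}\in\mathbb F[[t]]$ with
$$\xi_{i,\alpha}(0)=\alpha,\qquad g(\xi_{i,\alpha})=t^{B_i}.$$
Newton iteration computes it modulo $t^L$ in time $\mathrm{poly}(L,n)$. In the product $\prod_{\alpha'\in T}(\xi_{i,\alpha}-\alpha')=t^{B_i}$, every factor with $\alpha'\ne\alpha$ is a unit. Hence
$$\operatorname{ord}(\xi_{i,\alpha}-\alpha)=B_i.\tag{1}$$

The *branch* at $\mathbf a\in T^m$ is $\boldsymbol\xi_{\mathbf a}=(\xi_{1,a_1},\dots,\xi_{m,a_m})$. For $F\in\mathbb F[t,\mathbf x]$, write
$$F_{\mathbf a}=F(t,\boldsymbol\xi_{\mathbf a})\in\mathbb F[[t]].$$
For $Q\in\mathbb F[t,\mathbf x,Y]$, define $Q_{\mathbf a}\in\mathbb F[[t]][Y]$ in the same way.

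**Lemma 4.2.** *Let $\mathbf a\in T^m$.*

1. *If $R\in\langle\mathbf z\rangle^u$, then $\operatorname{ord}R(\boldsymbol\xi_{\mathbf a}-\mathbf a)\ge uB$.*
2. *The linear map $P\mapsto P_{\mathbf a}\bmod t^{d\beta+1}$ is injective on $\mathbb F_{\le d}[\mathbf x]$.*

*Proof.* By (1), the series $(\boldsymbol\xi_{\mathbf a}-\mathbf a)^{\mathbf e}$ has order $\sum_iB_ie_i\ge B|\mathbf e|$. This gives the first part. For $|\mathbf e|\le d$, these orders are distinct and at most $d\beta$. Expanding a nonzero $P$ in the monomials $(\mathbf x-\mathbf a)^{\mathbf e}$ therefore gives $\operatorname{ord}P_{\mathbf a}\le d\beta$. ∎

### 4.2 Counting zeros on the curve

Let $\mathbb L\subseteq\mathbb F((t))$ be the field generated over $\mathbb F(t)$ by all the $\xi_{i,\alpha}$. For each $i$, these series are the $n$ distinct roots of $g(X)-t^{B_i}$. So $\mathbb L/\mathbb F(t)$ is a finite Galois extension.

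An automorphism $\tau$ of this extension permutes the roots of each $g(X)-t^{B_i}$. It thus permutes $T^m$, by the rule $\tau(\boldsymbol\xi_{\mathbf a})=\boldsymbol\xi_{\tau\mathbf a}$, and
$$\tau(F_{\mathbf a})=F_{\tau\mathbf a}\qquad\text{for all }F\in\mathbb F[t,\mathbf x].\tag{2}$$
Call $Z\subseteq T^m$ *closed* if every $\tau$ maps it to itself. Intersections and complements of closed sets are closed. The Galois group appears only in the analysis.

Give $t$ weight $1$ and each $x_i$ weight $w$.

**Lemma 4.3.** *Let $F\in\mathbb F[t,\mathbf x]$ have weighted degree at most $D$.*

1. *The set $\{\mathbf a:F_{\mathbf a}=0\}$ is closed.*
2. *If $Z$ is closed and $F_{\mathbf a}\ne0$ for all $\mathbf a\in Z$, then $\sum_{\mathbf a\in Z}\operatorname{ord}F_{\mathbf a}\le D|Z|$.*
3. *If $F_{\mathbf a}\ne0$, then $\operatorname{ord}F_{\mathbf a}\le DN$.*

*Proof.* The first part follows from (2).

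For the second, let $\Pi=\prod_{\mathbf a\in Z}F_{\mathbf a}\ne0$. By (2), $\Pi$ is fixed by the Galois group, so $\Pi\in\mathbb F(t)$. Each $\xi_{i,\alpha}$ is integral over $\mathbb F[t]$, and hence so is $\Pi$. Thus $\Pi\in\mathbb F[t]$.

Extend the valuation $-\deg$ from $\mathbb F(t)$ to $\mathbb L$, and write $\deg$ for the negative of the extension. If $\deg\xi_{i,\alpha}>0$, the leading term of $g$ dominates, so
$$n\deg\xi_{i,\alpha}=\deg g(\xi_{i,\alpha})=B_i\le\beta.$$
In all cases, then, $\deg\xi_{i,\alpha}\le w$. It follows that $\deg F_{\mathbf a}\le D$ and $\deg\Pi\le D|Z|$. The order of a nonzero polynomial is at most its degree, which proves the second part.

For the third, apply the second part to the closed set $\{\mathbf a:F_{\mathbf a}\ne0\}$. ∎

## 5 Zero patterns of roots

This section finds which of several given affine conditions each root of a polynomial satisfies, without computing the roots.

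**Theorem 5.1.** *Let $J,\ell\ge1$. Let $H\in\mathbb F[t,Y]$ satisfy $H(0,Y)\ne0$ and $\deg_YH\le\ell$, and let $\psi_1,\dots,\psi_R$ be affine forms on $\mathbb F_{<J}[t]$. In deterministic time $\mathrm{poly}(\deg H,J,\ell,R)$, one can list at most $\ell$ subsets of $\{1,\dots,R\}$ with the following property. For every $y\in\mathbb F[[t]]$ with $H(t,y)\equiv0\pmod{t^{J\ell+1}}$, the list contains*
$$\{r:\psi_r(y\bmod t^J)=0\}.$$

### 5.1 The tree of roots

We recall the tree of [RR00], over the algebraic closure $\overline{\mathbb F}$. Its nodes at level $j$ are polynomials in $\overline{\mathbb F}_{<j}[t]$, and the only node at level $0$ is $0$. For a node $v$ at level $j$, write
$$H(t,v+t^jY)=t^{\nu_v}H_v(t,Y),\qquad h_v(Y):=H_v(0,Y)\ne0.$$
The children of $v$ are the polynomials $v+\zeta t^j$, where $\zeta$ ranges over the distinct roots of $h_v$.

**Claim 5.2.** *At each level $j$ we have $\sum_v\deg h_v\le\ell$ and $\nu_v\le j\ell$, and there are at most $\ell$ nodes. For $y$ as in Theorem 5.1, $y\bmod t^J$ is a node at level $J$.*

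*Proof.* The bounds hold at level $0$. Let $\zeta$ be a root of $h_v$ of multiplicity $k$, and let $v'$ be the corresponding child. Write $H_v(t,\zeta+Y)=\sum_iC_i(t)Y^i$, so that $C_k(0)\ne0$. Then
$$H(t,v'+t^{j+1}Y)=t^{\nu_v}\sum_it^iC_i(t)Y^i.$$
The term $i=k$ of the sum has order $k$, and every later term has larger order. Hence $\nu_{v'}\le\nu_v+k$ and $\deg h_{v'}\le k$. The multiplicities $k$ sum to $\deg h_v$, so all three bounds follow by induction.

Now suppose $j<J$ and $v=y\bmod t^j$ is a node. Write $y=v+t^j\tilde y$. Then $t^{\nu_v}H_v(t,\tilde y)\equiv0\pmod{t^{J\ell+1}}$ and $\nu_v\le J\ell$. So $h_v(\tilde y(0))=0$, which means that $y\bmod t^{j+1}$ is a child of $v$. ∎

### 5.2 Description of the algorithm

Assume for now that $\mathbb F$ is perfect, and that in characteristic $p$ we can take $p$-th roots.

A *package* is a pair $(A,v)$ with $v\in A[t]$. Here $A$ is a reduced finite-dimensional commutative $\mathbb F$-algebra, given by a multiplication table. Such an algebra is a product of separable field extensions. It therefore has exactly $\dim A$ homomorphisms $\chi:A\to\overline{\mathbb F}$ of $\mathbb F$-algebras. The package *represents* the polynomials $\chi(v)$.

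For $b\in A$, we have $A\cong A/bA\times A/\operatorname{Ann}(b)$. The element $b$ is zero in the first factor and a unit in the second. To *split along $b$* is to replace the package by its images in the nonzero factors. This takes only linear algebra and does not change the polynomials represented.

**Algorithm 1: Zero patterns.**

1. Start with the package $(\mathbb F,0)$.
2. For $j=0,\dots,J-1$:
   - (a) Split each package $(A,v)$ along all coefficients of $H(t,v+t^jY)\in A[t,Y]$. Each coefficient is now zero or a unit.
   - (b) For each resulting package, let $h\in A[Y]$ be the coefficient of the lowest power of $t$ present. Discard the package if $\deg h=0$.
   - (c) Otherwise, let $A'$ be the quotient of $A[Y]/(h)$ by its nilradical. Replace the package by $(A',v+\zeta t^j)$, where $\zeta$ is the image of $Y$.
3. Split each package along $\psi_1(v),\dots,\psi_R(v)$. For each resulting package, output $\{r:\psi_r(v)=0\}$.

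### 5.3 Correctness and running time of Algorithm 1

*Proof of Theorem 5.1.* We claim that after $j$ rounds the packages represent exactly the nodes at level $j$, each once. After step 2(a), we have $\chi(h)=h_{\chi(v)}$ for every $\chi$. The homomorphisms $A'\to\overline{\mathbb F}$ correspond to the pairs $(\chi,\zeta_0)$ with $\zeta_0$ a root of $\chi(h)$. So step 2(c) replaces each node by its children, proving the claim. Claim 5.2 now shows that the output has the required property and consists of at most $\ell$ sets.

By the same claim, there are never more than $\ell$ packages, and every algebra formed has dimension at most $\ell$. This includes $A[Y]/(h)$, whose dimension is $\sum_\chi\deg h_{\chi(v)}$. It remains to compute the nilradical of a commutative algebra $C$ of dimension at most $\ell$, with basis $b_1,b_2,\dots$.

- Suppose the characteristic is zero or exceeds $\ell$. By Newton's identities, $b$ is nilpotent exactly when $\operatorname{Tr}(bc)=0$ for all $c\in C$. This is a linear system.
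- Suppose the characteristic is $p\le\ell$. Let $q$ be the least power of $p$ with $q\ge\ell$. Then $\sum_i\lambda_ib_i$ is nilpotent exactly when $\sum_i\lambda_i^qb_i^q=0$. Solve this linear system for the $\lambda_i^q$, and take coordinatewise $q$-th roots of a basis of solutions.

Finally, we remove the assumption on $\mathbb F$ by running the algorithm over its perfect closure. Roots are taken only when $p\le\ell$, and otherwise the computation stays in $\mathbb F$.

When $p\le\ell$, keep a global counter $k$, initially $0$, and let a stored element $\lambda\in\mathbb F$ stand for $\lambda^{1/p^k}$. Field operations and zero tests apply directly to the stored elements. To take the $p$-th root of one element, increment $k$, leave that element unchanged, and raise all other stored elements to the power $p$. The overhead is polynomial. The output consists of subsets, so it needs no conversion. ∎

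## 6 Multivariate multiplicity code list decoder

### 6.1 Description of the list decoder

Set
$$D_0=\lfloor\theta(\mu+1)B\rfloor+1,\qquad D=D_0+m\beta,\qquad J=d\beta+1.$$
Since $\theta<s$ and $\beta\le2B$,
$$D\le\mu B\theta+(s+1+2m)B=\mu B(\theta+\varepsilon).\tag{3}$$

For each $\mathbf a\in T^m$, substitute the branch into the received polynomial $f(\mathbf a)\in\mathbb F_{<s}[\mathbf z]$ to get
$$r_{\mathbf a}=f(\mathbf a)(\boldsymbol\xi_{\mathbf a}-\mathbf a)\in\mathbb F[[t]].$$
By Lemma 4.2, we can also compute a linear map $\Lambda_{\mathbf a}:\mathbb F_{<J}[t]\to\mathbb F_{\le d}[\mathbf x]$ with $\Lambda_{\mathbf a}(P_{\mathbf a}\bmod t^J)=P$ for all $P\in\mathbb F_{\le d}[\mathbf x]$.

**Algorithm 2: List decoder.** Set $Z\gets T^m$. While $Z\ne\emptyset$, do the following.

1. Choose $E\subseteq\{0,\dots,n-1\}^m$ with $|E|=|Z|$ such that the matrix $(\mathbf a^{\mathbf e})_{\mathbf a\in Z,\mathbf e\in E}$ is invertible.
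2. Find a nonzero $Q\in\mathbb F[t,\mathbf x,Y]$ in the span of the monomials
$$t^j\mathbf x^{\mathbf e}Y^k\qquad(\mathbf e\in E,\ \ j+dwk<D_0)$$
such that, writing $Q_{\mathbf a}(r_{\mathbf a}+Y)=\sum_kC_{\mathbf a,k}(t)Y^k$,
$$\operatorname{ord}C_{\mathbf a,k}\ge(\mu-k)sB\qquad(\mathbf a\in Z,\ 0\le k<\mu).\tag{4}$$
3. Let $Z^+=\{\mathbf a\in Z:Q_{\mathbf a}\ne0\}$.
4. For each $\mathbf a\in Z^+$:
   - (a) Let $t^\nu$ be the largest power of $t$ dividing $Q_{\mathbf a}$. Put $H=t^{-\nu}Q_{\mathbf a}\bmod t^{JD+1}$.
   - (b) Run Algorithm 1 on $H$ with $\ell=D$. The affine forms are the $M$ coordinates of $y\mapsto\mathsf{Enc}(\Lambda_{\mathbf a}(y))-f$.
   - (c) For each set $S$ returned, solve the linear system requiring $\mathsf{Enc}(P)$ to equal $f$ on the coordinates in $S$. If it has a unique solution $P\in\mathbb F_{\le d}[\mathbf x]$, and $\operatorname{agr}(f,P)>\theta N$, add $P$ to the output.
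5. Set $Z\gets Z\setminus Z^+$.

### 6.2 Analysis of the list decoder

We first show that the algorithm can be carried out and terminates.

**Claim 6.1.** *Steps 1 and 2 are always possible. The sets $Z^+$ from the successive rounds are nonempty and closed, and they partition $T^m$.*

*Proof.* The monomials with individual degrees less than $n$ span all functions on $T^m$, and hence all functions on $Z$. Gaussian elimination therefore finds $E$.

Condition (4) imposes $|Z|\,sB\mu(\mu+1)/2$ homogeneous linear equations on the coefficients of $Q$. The number of unknowns is
$$|Z|\sum_{k\ge0}\max\{D_0-dwk,0\}\ \ge\ |Z|\frac{D_0^2}{2dw}\ >\ |Z|\frac{\theta^2(\mu+1)^2B^2}{2dw}\ =\ |Z|\frac{sB\mu(\mu+1)}2.$$
The first inequality compares the sum with an integral. The equality uses $\theta^2=sd/n$ and $w=(\mu+1)B/(\mu n)$. So a nonzero solution exists.

Write $Q=\sum_{\mathbf e\in E}q_{\mathbf e}(t,Y)\mathbf x^{\mathbf e}$. The vector $(Q_{\mathbf a})_{\mathbf a\in Z}$ is the product of the matrix $(\boldsymbol\xi_{\mathbf a}^{\mathbf e})$ with the nonzero vector $(q_{\mathbf e})$. This matrix reduces modulo $t$ to the matrix of step 1, so it is invertible over $\mathbb F[[t]]$. Thus $Z^+\ne\emptyset$.

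Apply Lemma 4.3(1) to each coefficient of $Q$ as a polynomial in $Y$. This shows that $\{\mathbf a:Q_{\mathbf a}=0\}$ is closed. By induction, $Z$ and $Z^+$ are closed in every round. Each round removes $Z^+$ from $Z$, so these sets partition $T^m$. ∎

Now fix $P\in\mathbb F_{\le d}[\mathbf x]$ with $\operatorname{agr}(f,P)>\theta N$, and write $u_{\mathbf a}=u_{\mathbf a}(f,P)$.

**Claim 6.2.** *In every round, $\operatorname{ord}Q_{\mathbf a}(P_{\mathbf a})\ge\mu Bu_{\mathbf a}$ for all $\mathbf a\in Z$.*

*Proof.* Lemma 4.2(1), applied to $P(\mathbf a+\mathbf z)-f(\mathbf a)$, gives $\operatorname{ord}(P_{\mathbf a}-r_{\mathbf a})\ge u_{\mathbf a}B$. We have
$$Q_{\mathbf a}(P_{\mathbf a})=\sum_kC_{\mathbf a,k}\,(P_{\mathbf a}-r_{\mathbf a})^k.$$
A term with $k\ge\mu$ has order at least $\mu Bu_{\mathbf a}$. By (4), a term with $k<\mu$ has order at least $(\mu-k)sB+ku_{\mathbf a}B$. This is at least $\mu Bu_{\mathbf a}$ because $u_{\mathbf a}\le s$. ∎

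**Claim 6.3.** *In some round there is an $\mathbf a\in Z^+$ with $Q_{\mathbf a}(P_{\mathbf a})=0$.*

*Proof.* Let $\bar u=\operatorname{agr}(f,P)/N$. Both $(N\bar u)^2$ and $(N\theta)^2=sdn^{2m-1}$ are integers, so $\bar u^2-\theta^2\ge N^{-2}$. Since $\bar u+\theta<2s$, it follows that $\bar u>\theta+\varepsilon$.

The sets $Z^+$ partition the grid, so in some round the average of $u_{\mathbf a}$ over $Z^+$ is at least $\bar u$. In that round let $F=Q(t,\mathbf x,P(\mathbf x))$, so that $F_{\mathbf a}=Q_{\mathbf a}(P_{\mathbf a})$. A monomial $t^j\mathbf x^{\mathbf e}Y^k$ of $Q$ contributes to $F$ terms of weighted degree at most
$$j+w|\mathbf e|+dwk<D_0+m\beta=D.$$
On the other hand, Claim 6.2 and (3) give
$$\sum_{\mathbf a\in Z^+}\operatorname{ord}F_{\mathbf a}\ \ge\ \mu B\bar u\,|Z^+|\ >\ D\,|Z^+|.$$
The set $Z^+$ is closed, so Lemma 4.3(2) forces $F_{\mathbf a}=0$ for some $\mathbf a\in Z^+$. ∎

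*Proof of Theorem 3.3.* Note that $\theta N=\sqrt\rho\,sN$. By the test in step 4(c), every output has the required agreement.

Conversely, let $P$ be as above, and take the round and the point $\mathbf a$ from Claim 6.3. Then $H(0,Y)\ne0$, $\deg_YH\le D$ and $H(t,P_{\mathbf a})\equiv0\pmod{t^{JD+1}}$. Also $\Lambda_{\mathbf a}(P_{\mathbf a}\bmod t^J)=P$. By Theorem 5.1, step 4(b) returns the set $S$ of all coordinates on which $\mathsf{Enc}(P)$ equals $f$.

The polynomial $P$ solves the linear system for $S$. Any solution $P'$ satisfies $\operatorname{mult}(P-P',\mathbf b)\ge u_{\mathbf b}$ for every $\mathbf b\in T^m$. Hence
$$\sum_{\mathbf b}\operatorname{mult}(P-P',\mathbf b)>\sqrt\rho\,sN\ge\rho sN=dn^{m-1},$$
and Lemma 3.2 gives $P'=P$. So $P$ is output.

For the running time, there are at most $N$ rounds, and all parameters are $M^{O(1)}$. Every coefficient of $Q$ as a polynomial in $Y$ has weighted degree at most $D$. By Lemma 4.3(3), either $Q_{\mathbf a}=0$ or $\nu\le DN$. It therefore suffices to compute all power series modulo $t^L$, where
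$$L=\mu sB+DN+JD+1=M^{O(1)}.$$
Every step then consists of truncated power series arithmetic, linear algebra of polynomial size, or a call to Algorithm 1 on an input of polynomial size. ∎

## 7 A faster unique decoder

### 7.1 Fractional words and their properties

A *fractional word* of order $s$ is a received word $f:T^m\to\mathbb F_{<s}[\mathbf z]$ together with a rational *precision* $\sigma:T^m\to[0,s]$. The *score* of $P$ is
$$\operatorname{sc}(P)=\sum_{\mathbf a\in T^m}\phi\big(u_{\mathbf a}(f,P),\sigma(\mathbf a)\big),\qquad \phi(u,\sigma)=2\min\{u,\sigma\}-\sigma.$$
We will find the polynomial of degree at most $d$ with $\operatorname{sc}(P)>dn^{m-1}$, if there is one. For $\sigma\equiv s$, this is exactly the condition in Theorem 3.4.

**Lemma 7.1.** *Distinct $P,P'\in\mathbb F_{\le d}[\mathbf x]$ satisfy $\operatorname{sc}(P)+\operatorname{sc}(P')\le2dn^{m-1}$.*

*Proof.* Let $u,u'$ be the agreement orders of $P,P'$ at $\mathbf a$. Then
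$$\phi(u,\sigma)+\phi(u',\sigma)\le2\min\{u,u'\}\le2\operatorname{mult}(P-P',\mathbf a).$$
Sum over $\mathbf a$ and apply Lemma 3.2. ∎

**Lemma 7.2.** *For $m=1$ and any $k\ge0$, the polynomial of degree at most $k$ with score greater than $k$ can be found, if it exists, in time polynomial in $s$, $n$ and the bit length of $\sigma$.*

*Proof.* Scores are at most $sn$, so we may assume $k<sn$. We use the Welch–Berlekamp decoder with varying multiplicities from [BHKS23, Section 4]. Given integers $s_a\ge0$, it finds in polynomial time the polynomial of degree at most $k$ with
$$\sum_a\big(s_a-\min\{u_a,s_a\}\big)<\tfrac12\Big(\sum_as_a-k\Big),$$
if there is one. This inequality is equivalent to $\sum_a\phi(u_a,s_a)>k$.

For uniform $\vartheta\in[0,1)$, let $s_a=\lfloor\sigma(a)+\vartheta\rfloor\le s$. This rounds $\sigma(a)$ to an adjacent integer and has mean $\sigma(a)$. Since $u_a$ is an integer, $\phi(u_a,\cdot)$ is affine between consecutive integers. So the mean of $\sum_a\phi(u_a,s_a)$ is the score, and some $\vartheta$ makes this sum exceed $k$. At most $n+1$ vectors $(s_a)$ arise. Try each, and check the score of the result. ∎

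### 7.2 Description of the unique decoder

Write $\mathbf x=(\mathbf x',y)$ and $\mathbf z=(\mathbf z',z_m)$. Let
$$\pi_k(y)=y^{k\bmod n}\,g(y)^{\lfloor k/n\rfloor},$$
which is monic of degree $k$. Every $P\in\mathbb F_{\le d}[\mathbf x]$ can be written uniquely as $\sum_{k=0}^dP_k(\mathbf x')\pi_k(y)$ with $\deg P_k\le d-k$.

**Algorithm 3: Unique decoder.** The input is a fractional word $(f,\sigma)$ of order $s$ and a degree bound $d<sn$. The output is a polynomial together with its encoding, or failure.

If $m=1$, use Lemma 7.2. Otherwise set $\tilde f\gets f$, and do the following for $k=d,d-1,\dots,0$.

1. For each $\mathbf a'\in T^{m-1}$ and $\mathbf e\in\mathbb Z_{\ge0}^{m-1}$ with $|\mathbf e|<s$, form the univariate fractional word of order $s-|\mathbf e|$ given by
$$b\mapsto\Big(\operatorname{Coeff}_{\mathbf z'^{\mathbf e}}\tilde f(\mathbf a',b),\ \max\{\sigma(\mathbf a',b)-|\mathbf e|,0\}\Big).$$
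Decode it by Lemma 7.2 with degree bound $k$. On success, call the result $G_{\mathbf a',\mathbf e}$ and write its score as $k+n\gamma_{\mathbf a',\mathbf e}$. On failure, set $G_{\mathbf a',\mathbf e}=0$ and $\gamma_{\mathbf a',\mathbf e}=0$.
2. Set $s'=s-\lfloor k/n\rfloor$, and define
$$f'(\mathbf a')=\sum_{|\mathbf e|<s'}\operatorname{Coeff}_{y^k}(G_{\mathbf a',\mathbf e})\,\mathbf z'^{\mathbf e},\qquad \sigma'(\mathbf a')=\min_{|\mathbf e|<s}\big(|\mathbf e|+\gamma_{\mathbf a',\mathbf e}\big).$$
3. Recursively decode $(f',\sigma')$, of order $s'$, with degree bound $d-k$. Fail if this call fails. Otherwise call its result $P_k$, and subtract $\mathsf{Enc}(P_k\pi_k)$ from $\tilde f$.

Finally, return $P=\sum_kP_k\pi_k$ and its encoding $f-\tilde f$ if $\operatorname{sc}(P)>dn^{m-1}$. Otherwise fail.

The recursive call is valid because $0\le\sigma'(\mathbf a')\le\gamma_{\mathbf a',\mathbf 0}\le s-k/n\le s'$ and $d-k<s'n$.

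### 7.3 Analysis of the unique decoder

Let $P=\sum_jP_j\pi_j$ have score greater than $dn^{m-1}$. Suppose that $P_d,\dots,P_{k+1}$ have been found correctly. Then $\tilde P=\sum_{j\le k}P_j\pi_j$ has the same agreement orders with $\tilde f$ as $P$ has with $f$.

Fix $\mathbf a'$ and drop it from the subscripts. Let $S$ be the contribution of the column $\{\mathbf a'\}\times T$ to $\operatorname{sc}(P)$. Put $u'=u_{\mathbf a'}(f',P_k)$ and $\sigma'=\sigma'(\mathbf a')$.

**Claim 7.3.** $\phi(u',\sigma')\ge(S-k)/n$.

*Proof.* Let $R_{\mathbf e}(y)=\operatorname{Coeff}_{\mathbf z'^{\mathbf e}}\tilde P(\mathbf a'+\mathbf z',y)$. It has degree at most $k$, and its coefficient of $y^k$ is $\operatorname{Coeff}_{\mathbf z'^{\mathbf e}}P_k(\mathbf a'+\mathbf z')$. Let $S_{\mathbf e}$ be its score against the word of step 1.

Suppose $\tilde P$ has agreement order $u$ at a point $(\mathbf a',b)$ of precision $\sigma$. Then $R_{\mathbf e}$ has agreement order at least $u-|\mathbf e|$ at $b$. If $\sigma>|\mathbf e|$, the point $b$ contributes at least
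$$2\min\{u-|\mathbf e|,\sigma-|\mathbf e|\}-(\sigma-|\mathbf e|)=\phi(u,\sigma)-|\mathbf e|$$
to $S_{\mathbf e}$. If $\sigma\le|\mathbf e|$, it contributes $0$, which is again at least $\phi(u,\sigma)-|\mathbf e|$. Summing over $b$ gives
$$S\le S_{\mathbf e}+n|\mathbf e|.\tag{5}$$

If $S_{\mathbf e}>k$, then step 1 returns $R_{\mathbf e}$. So $S_{\mathbf e}\le k+n\gamma_{\mathbf e}$ in all cases. By (5), $(S-k)/n\le|\mathbf e|+\gamma_{\mathbf e}$ for every $\mathbf e$, and thus $(S-k)/n\le\sigma'$. This proves the claim when $u'\ge\sigma'$.

If $u'<\sigma'$, then $u'<s'$, so some $\mathbf e$ with $|\mathbf e|=u'$ has $G_{\mathbf e}\ne R_{\mathbf e}$. Moreover $\gamma_{\mathbf e}\ge\sigma'-u'>0$, so $G_{\mathbf e}$ has score $k+n\gamma_{\mathbf e}$. Lemma 7.1 gives $S_{\mathbf e}\le k-n\gamma_{\mathbf e}$. By (5),
$$(S-k)/n\le u'-\gamma_{\mathbf e}\le2u'-\sigma'=\phi(u',\sigma').\qquad∎$$

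*Proof of Theorem 3.4.* Sum Claim 7.3 over $\mathbf a'$. The score of $P_k$ against $(f',\sigma')$ is at least
$$\frac{\operatorname{sc}(P)-kn^{m-1}}n>(d-k)n^{m-2}.$$
By induction on $m$, the recursive call returns $P_k$. By downward induction on $k$, the algorithm returns $P$. The final test rules out incorrect outputs, and Lemma 7.1 gives uniqueness.

For the running time, start from $\sigma\equiv s$. Precisions at recursion depth $j$ are multiples of $n^{-j}$, so they have $O(m\log n+\log s)$ bits.

Write $M(m,s)=n^m\binom{m+s-1}{m}$. Each value of $k$ needs at most $M(m,s)$ univariate decodings. The polynomial $\pi_k$ vanishes to order at least $\lfloor k/n\rfloor$ at every point of $T$. So each coefficient of $\mathsf{Enc}(P_k\pi_k)$ is either zero or the product of a Taylor coefficient of $\pi_k$ and a coefficient of the order-$s'$ encoding of $P_k$. The recursive call supplies that encoding.

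The work outside recursive calls is therefore at most $C\cdot M(m,s)$, where $C$ is a polynomial in the top-level values of $m,s,n$. Each value of $s'$ occurs for at most $n$ values of $k$. The running time $W$ thus satisfies
$$W(m,s)\le C\,M(m,s)+n\sum_{s'=1}^sW(m-1,s').$$
Since $n\sum_{s'=1}^sM(m-1,s')=M(m,s)$, induction gives $W(m,s)\le mC\,M(m,s)$. ∎

## References

- [AGG26] O. Alrabiah, R. Goyal, V. Guruswami. Combinatorial limitations of list-decoding Reed–Solomon codes. arXiv:2611.07607.
- [BCPZZ26] J. Brakensiek, Y. Chen, A. Putterman, Z. Zhang, K. Z. Zheng. Algorithmic list decoding of Reed–Solomon codes up to capacity. arXiv:2609.08005.
- [BHKS23] S. Bhandari, P. Harsha, M. Kumar, A. Shankar. Algorithmizing the multiplicity Schwartz–Zippel lemma. SODA 2023; *TheoretiCS* 4, Article 29, 2025.
- [BHKSu21] S. Bhandari, P. Harsha, M. Kumar, M. Sudan. Decoding multivariate multiplicity codes on product sets. STOC 2021.
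- [CHK25] S. Chatterjee, P. Harsha, M. Kumar. Deterministic list decoding of Reed–Solomon codes. arXiv:2511.05176.
- [DDD85] J. Della Dora, C. Dicrescenzo, D. Duval. About a new method for computing in algebraic number fields. EUROCAL 1985.
- [DKSS13] Z. Dvir, S. Kopparty, S. Saraf, M. Sudan. Extensions to the method of multiplicities, with applications to Kakeya sets and mergers. *SIAM J. Comput.* 42, 2013.
- [For66] G. D. Forney. Generalized minimum distance decoding. *IEEE Trans. Inf. Theory* 12, 1966.
- [GS99] V. Guruswami, M. Sudan. Improved decoding of Reed–Solomon and algebraic-geometry codes. *IEEE Trans. Inf. Theory* 45, 1999.
- [GT11] O. Geil, C. Thomsen. List decoding of a class of affine variety codes. arXiv:1101.4999.
- [HKS26] P. Harsha, M. Kumar, R. Saptharishi. Reed–Solomon codes at capacity: algorithmic list-decoding and proximity gaps. arXiv:2610.08610.
- [Jer26] F. G. Jeronimo. Algorithmic list decoding at capacity and optimal proximity gaps for Reed–Solomon codes. arXiv:2609.05870.
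- [KK17] J. Y. Kim, S. Kopparty. Decoding Reed–Muller codes over product sets. *Theory of Computing* 13(21), 2017.
- [Kop15] S. Kopparty. List-decoding multiplicity codes. *Theory of Computing* 11(5), 2015.
- [KSY14] S. Kopparty, S. Saraf, S. Yekhanin. High-rate codes with sublinear-time decoding. *J. ACM* 61, 2014.
- [Nie01] R. R. Nielsen. *List decoding of linear block codes.* PhD thesis, Technical University of Denmark, 2001.
- [PSW91] R. Pellikaan, B.-Z. Shen, G. J. M. van Wee. Which linear codes are algebraic-geometric? *IEEE Trans. Inf. Theory* 37, 1991.
- [PW04] R. Pellikaan, X.-W. Wu. List decoding of $q$-ary Reed–Muller codes. *IEEE Trans. Inf. Theory* 50, 2004.
- [RR00] R. M. Roth, G. Ruckenstein. Efficient decoding of Reed–Solomon codes beyond half the minimum distance. *IEEE Trans. Inf. Theory* 46, 2000.
- [Ven24] S. Venkitesh. Polynomials, divided differences, and codes. arXiv:2412.01755.
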